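\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\bF}{\overline{F}}
\def\ord{\operatorname{ord}}
\def\div{\operatorname{div}}
\def\gon{\operatorname{gon}}
\def\End{\operatorname{End}}
\def\Gal{\operatorname{Gal}}
\def\Pic{\operatorname{Pic}}

\title{Constant cycle curves of every order on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every complex projective $K3$ surface, and for every $n\geq 1$, the constant cycle curves of order exactly $n$ are dense in the classical topology. They can be chosen to have arbitrarily large gonality. Curves of prescribed order had been found on Kummer surfaces by Huang \cite{huan}, and density for curves of some bounded order is due to Voisin \cite{huyb} and Chen and Gounelas \cite{chgo}. We bound the order of a torsion multisection of a family of elliptic curves from below by means of a higher Chow cycle. We then move to a second family, where the order can be adjusted to any given value.
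\end{abstract}

\section{Introduction}

This paper determines which integers occur as the order of a constant cycle curve on a given $K3$ surface. These curves were introduced by Huybrechts \cite{huyb} as a generalization of rational curves, and the order is their basic invariant.

Let $X$ be a complex projective $K3$ surface. By Beauville and Voisin \cite{bevo}, all points on rational curves in $X$ have the same class $c_X\in CH_0(X)$. An integral curve $\Gamma\subset X$, with generic point $\eta$, is a {\em constant cycle curve} if the class
$$[\eta]-c_X\ \in\ CH_0(X_{\C(\Gamma)})$$
is torsion. This happens exactly when every closed point of $\Gamma$ has class $c_X$. The {\em order} of $\Gamma$ is the order of this torsion class. A linear system contains only finitely many constant cycle curves of bounded order \cite{huyb}.

\begin{ques}\label{question}
Does every projective $K3$ surface contain a constant cycle curve of each order $n\geq 1$? Are the curves of order $n$ dense?
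\end{ques}

Here is what was known.
\begin{itemize}
\item Rational curves have order one. Every $X$ contains infinitely many of them, by a theorem completed by Chen, Gounelas and Liedtke \cite{cgl}.

\item Huybrechts \cite{huyb} showed that curves of torsion points in families of elliptic curves, and fixed curves of non-symplectic automorphisms, are constant cycle curves. From the latter he obtained non-rational curves of order one on some special $K3$ surfaces. He also found a curve of order at most four on the generic quartic.

\item Huybrechts conjectured that on each $X$ the curves of order at most $n$ are dense for {\em some} $n$ \cite[Conjecture 2.3]{huyb}. Voisin proved this for generic $X$ in the appendix to \cite{huyb}, and Chen and Gounelas \cite{chgo} proved it for all $X$.

\item Huang \cite{huan} took up the problem of whether every positive integer is an order at all. He proved that for each $n$ there is a Kummer surface containing a smooth elliptic constant cycle curve of order $n$.
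\end{itemize}

A construction of a constant cycle curve usually comes with an upper bound for its order, but with no lower bound. To our knowledge it was not known that the orders are unbounded on a single $K3$ surface of Picard number one. We answer both parts of Question \ref{question} for all $X$ and all $n$.

\begin{thm}\label{main}
Let $X$ be a complex projective $K3$ surface and let $n$ and $k$ be positive integers. There are a smooth projective curve $C$ of gonality greater than $k$, and morphisms $\nu_j:C\to X$ for $j\geq 1$, such that
\begin{itemize}
\item each $\nu_j$ is birational onto its image;
\item each $\nu_j(C)$ is a constant cycle curve of order exactly $n$;
\item the union of the $\nu_j(C)$ is dense in $X$ in the classical topology.
\end{itemize}
\end{thm}

For $n=1$ this gives non-rational curves of order one, of unbounded genus, on every projective $K3$ surface.

The proof runs as follows. Like Bogomolov and Tschinkel \cite{bots} and Voisin, we sweep out $X$ by a family of elliptic curves and produce new curves with the group law. In Section \ref{torsion} we show that a multisection of $N$-torsion points defines a class of order $N$, up to a bounded factor. If the order were smaller, two rational equivalences would combine to give an element of a higher Chow group, whose cohomology class is ruled out by Hodge theory.

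One would now like to pass to a suitable multiple, of order $n$. The difficulty is that the order of a curve is computed over its own function field, and this field can shrink when the multisection is replaced by a multiple. The cause is that conjugate points may differ by torsion, as they do on a torsion multisection.

We deal with this by using {\em two} families. In Section \ref{large} we show that a curve which has large height for one family has only bounded torsion differences when it is viewed as a multisection of the other. In Section \ref{proof} this gives a non-torsion section whose class has order divisible by $n$ and whose field of definition does not change under multiplication. Translating a point on a rational curve by suitable multiples of this section gives the curves of the theorem. Section \ref{consequences} contains some consequences.

\section{Notation}

\begin{itemize}
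\item $X$ -- a complex projective $K3$ surface, with an ample divisor $H$.
\item $T$ -- the orthogonal complement of $NS(X)$ in $H^2(X,\ZZ)$.
\item $CH$ -- Chow groups, with integer coefficients.
\item $\kappa_L(x)$ -- the class $[x]-c_X\in CH_0(X_L)$, for a field $L\supset\C$ and $x\in X(L)$.
\item $B$ -- the base of a family of curves of geometric genus one on $X$, with smooth completion $\overline B$ and function field $F$.
\item $f:E\to X_F$ -- the normalization of the generic member, and $d=\deg f^*H$.
\item $A$ -- the Jacobian of $E$, and $\A\to B$ the corresponding elliptic scheme.
\item $S$ -- a smooth projective model of $E$, with maps $\pi:S\to\overline B$ and $g:S\to X$.
\item $D_x$ -- the curve on $S$ defined by $x\in E(\bF)$, and $\Gamma_x=g(D_x)$.
\item $h(x)$ -- the height of $x$.
\item $B'$, $F'$, $E'$, $h'$, etc. -- the same objects for a second family.
\end{itemize}

\section{$K3$ surfaces and elliptic curves}

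\subsection{The order under field extension}

Let $L_1/L$ be an extension of degree $r$ of fields containing $\C$, and let $z\in CH_0(X_L)$. Pulling back to $L_1$ and pushing forward multiplies $z$ by $r$. So $z$ is torsion if and only if $z_{L_1}$ is, and in that case
\begin{equation}\label{transfer}
\ord(z_{L_1})\ \mid\ \ord(z)\ \mid\ r\cdot\ord(z_{L_1}).
\end{equation}

\subsection{Families of elliptic curves}

We use the following existence theorem.

\begin{thm}\label{existence}
Let $X$ be a complex projective $K3$ surface.
\begin{itemize}
\item[(a)] (Chen--Gounelas--Liedtke \cite{cgl}) $X$ contains infinitely many rational curves.
\item[(b)] (Chen--Gounelas \cite{chgo}) $X$ contains infinitely many one-parameter families of integral curves of geometric genus one whose normalizations have non-constant $j$-invariant.
\end{itemize}
\end{thm}

Take a family as in (b), parametrized by a smooth irreducible affine curve $B$ which is locally closed in a linear system. Thus different points of $B$ give different curves. Choose $S$ so that $\pi$ and $g$ are morphisms. After shrinking $B$, each fibre $S_b$ with $b\in B$ is smooth and is the normalization of the corresponding member.

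Choose a dense open set $X^\circ\subset X$ such that
\begin{itemize}
\item $g$ is finite \'etale over $X^\circ$, and $g^{-1}(X^\circ)\subset\pi^{-1}(B)$;
\item $g$ is injective on $S_b\cap g^{-1}(X^\circ)$ for every $b\in B$.
\end{itemize}
The second condition can be met because each $S_b$ has only finitely many points at which $g|_{S_b}$ fails to be injective, and these points lie on a curve in $S$.

For $x\in E(\bF)$, let $D_x\subset S$ be the closure of the image of $x$. It is a multisection of $\pi$ with function field $F(x)$. Conversely, let $\Gamma\subset X$ be an integral curve which meets $X^\circ$ and is not a member of the family. A component of $g^{-1}(\Gamma)$ dominating $\Gamma$ is then a multisection. So
\begin{equation}\label{lift}
\Gamma=\Gamma_x\ \text{ for some }x\in E(\bF),\quad\text{and}\quad [F(x):\C(\Gamma)]\leq\deg g .
\end{equation}
This applies to all but finitely many rational curves.

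Let $L/F$ be finite and $x\in E(L)$. We write $\kappa_L(x)$ for $\kappa_L(f(x))$. If $\Gamma_x$ is a curve, this is the pull-back of the class which defines the order of $\Gamma_x$. In particular it vanishes if $\Gamma_x$ is rational. Since $E(L)\neq\emptyset$ we have $A(L)=\Pic^0(E_L)$, and so a homomorphism $f_*:A(L)\to CH_0(X_L)$. For $P\in A(L)$,
\begin{equation}\label{additive}
\kappa_L(x+P)=\kappa_L(x)+f_*P,\qquad f_*\big(d[x]-f^*H\big)=d\,\kappa_L(x).
\end{equation}
For the second formula, note that $f(E)$ is linearly equivalent to a divisor defined over $\C$, and that the product of two divisors on $X$ is a multiple of $c_X$ \cite{bevo}. Hence $f_*f^*H=d\,c_X$.

As the $j$-invariant is not constant, the monodromy group of the family has finite index in $SL_2(\ZZ)$. This remains true after any finite base change.

\subsection{Heights}

Put
$$h(x)=\frac{g^*H\cdot D_x}{[F(x):F]}.$$
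This is a Weil height on $E(\bF)$ for the ample divisor $f^*H$. Let $w$ be the function of degree two on $A$ given by the first coordinate of a Weierstrass equation over $F$.

We need the following standard facts \cite[Chapters 5 and 6]{lang}. They hold because the Weil height defined by $w$ differs from the N\'eron--Tate height by a bounded function, and because, when $j$ is not constant, the Mordell--Weil group is finitely generated and the N\'eron--Tate height vanishes only on torsion points.
\begin{itemize}
\item[(H1)] If $x\in E(\bF)$ and $P\in A(\bF)$ is not torsion, then $h(x+mP)\to\infty$ as $m\to\infty$.
\item[(H2)] There is a constant $c_0$ such that $\deg w(P)\leq c_0[L:F]$ for every finite extension $L/F$ and every non-zero torsion point $P\in A(L)$.
\item[(H3)] Let $K\supset F$ be the function field of a curve over an algebraically closed field containing $\C$, and suppose $j(A)$ is a non-constant function on this curve. If $P\in A(K)$ is not torsion, then $\deg w(mP)\to\infty$.
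\item[(H4)] The torsion subgroup of $A(F)$ is finite.
\end{itemize}

The density statement will come from the next lemma, which is a well known consequence of Manin's theorem of the kernel.

\begin{lem}\label{dense}
Let $B_1\to B$ be a finite map from a smooth connected curve, and let $P$ be a non-torsion section of $\A$ over $B_1$. The points $t\in B_1(\C)$ for which $P(t)$ generates a dense subgroup of $\A_t(\C)$ are dense in the classical topology.
\end{lem}

\begin{proof}
On a small disc write a logarithm of $P$ as $\beta_1\omega_1+\beta_2\omega_2$, where $\omega_1,\omega_2$ is a basis of periods and the $\beta_i$ are real-valued and real analytic. Suppose the disc contains no point of the required kind. By the theorems of Kronecker and Baire, a non-trivial integral combination of $\beta_1$ and $\beta_2$ is constant on a smaller disc.

After a change of basis we may assume $\beta_2$ is constant. Then $\beta_1$ is holomorphic and real, so it is constant too. By analytic continuation $P$ gives a point of $(\R/\ZZ)^2$ fixed by the monodromy group. A point fixed by a subgroup of finite index in $SL_2(\ZZ)$ is torsion, which is a contradiction.
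\end{proof}

\section{Torsion sections and higher Chow cycles}\label{torsion}

In this section we prove the following lower bound.

\begin{thm}\label{lower}
Let $L_0/F$ be a finite extension with $E(L_0)\neq\emptyset$. There is an integer $c\geq1$ with the following property. If $Q\in A(\bF)$ has order $N$ and $L=L_0(A[N])$, then the order $m$ of $f_*Q$ in $CH_0(X_L)$ satisfies
$$m\mid N\qquad\text{and}\qquad N\mid cm.$$
\end{thm}

The first divisibility is clear. For the second we compare $f_*Q$ with a topological invariant.

\subsection{The monodromy of a transcendental class}

Let $B_0$ be the normalization of $B$ in $L_0$, and let $\pi:\E\to B_0$ be the pull-back of $S$. A point $o\in E(L_0)$ makes it an elliptic scheme. We still write $g$ for the map $\E\to X$. Let $G=\pi_1(B_0)$ and let $\Lambda\simeq\ZZ^2$ be the first cohomology of a fibre $\E_b$. Since $B_0$ is affine, the Leray spectral sequence gives
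$$0\longrightarrow H^1(G,\Lambda)\longrightarrow H^2(\E,\ZZ)\longrightarrow H^2(\E_b,\ZZ).$$

Fix $\tau\in T$ with $\tau\neq0$. It has degree zero on every curve in $X$, so $g^*\tau$ comes from a class
$$\theta\in H^1(G,\Lambda).$$
This class has infinite order. Otherwise, on a smooth completion of $\E$ to which $g$ extends, $g^*\tau$ would be a rational combination of boundary curves. It would then be orthogonal to $g^*T$, contradicting the non-degeneracy of $T$.

Let $G_N$ be the kernel of the action of $G$ on $\Lambda/N$. It is the fundamental group of the cover $B_N\to B_0$ with function field $L_0(A[N])$. The class $\theta$ restricts to a homomorphism
$$\theta_N:G_N\longrightarrow\Lambda/N.$$
The next lemma follows the pattern of the Kummer theory of Bashmakov and Ribet \cite{ribe}, with $\theta$ in the place of a rational point.

\begin{lem}\label{kummer}
There is an integer $c\geq1$ such that $\theta_N(G_N)\supset c\,(\Lambda/N)$ for all $N$.
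\end{lem}

\begin{proof}
We first show that $H^1(G/G_N,\Lambda/N)$ is killed by an integer $c_1\geq 1$ independent of $N$. This group injects by inflation into the continuous cohomology of the closure of the monodromy group in $SL_2(\widehat\ZZ)$. That closure contains, with finite index, a principal congruence subgroup $\Pi=\prod_\ell\Pi_\ell$ of some level $M$ divisible by $4$. It is therefore enough to find one non-zero integer which kills $H^1(\Pi,\Lambda/\ell^i)$ for all primes $\ell$ and all $i$.

\begin{itemize}
\item {\em Case 1 -- $\ell\nmid M$.} The central element $-1\in\Pi_\ell$ acts by $-1$ on the coefficients and trivially on cohomology. So the group is killed by $2$.

\item {\em Case 2 -- $\ell\mid M$.} Put $a=1+M$ and
$$t=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\qquad u_+=\begin{pmatrix}1&M\\0&1\end{pmatrix},\qquad u_-=\begin{pmatrix}1&0\\M&1\end{pmatrix}.$$
These elements generate $\Pi_\ell$ topologically. Take a cocycle, multiply it by $\det(t-1)$, and subtract a coboundary, to obtain a cocycle $z$ with $z(t)=0$. Then $z(t^{\pm1}st^{\mp1})=t^{\pm1}z(s)$ for all $s\in\Pi$.

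If $s$ lies in the product of the other factors of $\Pi$, this says $(t-1)z(s)=0$. Since $t^{\pm1}u_\pm t^{\mp1}=u_\pm^{a^2}$, it also gives
$$\big(1+u_\pm+\dots+u_\pm^{a^2-1}-t^{\pm1}\big)\,z(u_\pm)=0.$$
The matrix on the left is triangular, with determinant $(a^2-a)(a^2-a^{-1})\neq0$. So $z$ is killed by a power of $\ell$ which does not depend on $i$.
\end{itemize}
Only finitely many primes fall under Case 2, so $c_1$ exists.

Now let $r$ be the exponent of $\theta_N(G_N)$. The reduction of $r\theta$ modulo $N$ vanishes on $G_N$, so it is inflated from $G/G_N$. Hence $c_1r\theta\in N\cdot H^1(G,\Lambda)$. The group $H^1(G,\Lambda)$ is finitely generated, so some homomorphism from it to $\ZZ$ takes a value $c_2>0$ on $\theta$. We get $N\mid c_1c_2r$.

The subgroup $\theta_N(G_N)$ is stable under $G$ and contains an element $v$ of order $r$. The $\ZZ$-span of the monodromy group contains $c_3\End(\Lambda)$ for some $c_3\geq1$, and $\End(\Lambda)v=(N/r)(\Lambda/N)$. So we may take $c=c_1c_2c_3$.
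\end{proof}

\subsection{The class of a higher Chow cycle}

Let $Y$ be a smooth quasi-projective threefold. An element of the higher Chow group $CH^2(Y,1)$ is represented by a sum
$$\xi=\sum_i n_i\,(W_i,\psi_i)\qquad\text{with}\qquad\sum_i n_i\div\psi_i=0,$$
where $W_i\subset Y$ is an integral surface and $\psi_i\in\C(W_i)^*$. Let $\gamma(\psi_i)$ be the locally finite $3$-chain on $W_i$ given by the inverse image under $\psi_i$ of a general ray from $\infty$ to $0$. Its boundary is $\div\psi_i$. So $\sum n_i\gamma(\psi_i)$ is a cycle, and it defines
$$cl(\xi)\in H_3^{BM}(Y,\ZZ)=H^3(Y,\ZZ).$$

We recall why $cl(\xi)$ lies in the step $\mathrm F^2$ of the Hodge filtration. It is the push-forward of a class in $H_3^{BM}(W,\Q)$, where $W=\bigcup W_i$. This group injects into $H_3^{BM}(W^\circ,\Q)=H^1(W^\circ,\Q)(2)$ for a small smooth dense open set $W^\circ\subset W$. There the class is given by logarithmic derivatives of units, which are of type $(1,1)$ in $H^1(W^\circ)$. All these maps respect mixed Hodge structures, so $cl(\xi)$ is of type $(2,2)$.

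\begin{lem}\label{hodge}
Let $Y=X\times C$ for a smooth curve $C$, and let $\xi$ be as above. Then
$$pr_{C*}\big(cl(\xi)\cup pr_X^*\tau\big)=0\quad\text{in }H^1(C,\ZZ).$$
\end{lem}

\begin{proof}
We have $H^3(Y)=H^2(X)\otimes H^1(C)$. Write $cl(\xi)=\sum t_j\otimes\alpha_j$, where the $\alpha_j$ are a basis of $H^1(C,\ZZ)$ and $t_j\in H^2(X,\ZZ)$. Since $\mathrm F^2H^1(C)=0$, we have $\mathrm F^2H^3(Y)\subset\mathrm F^1H^2(X)\otimes H^1(C,\C)$. So each $t_j$ lies in $\mathrm F^1$, and hence in $NS(X)$ by the Lefschetz $(1,1)$ theorem. It is therefore orthogonal to $\tau$.
\end{proof}

\subsection{The lower bound}

The way we detect torsion cycles in cohomology with finite coefficients goes back to Bloch \cite{bloc}.

\begin{proof}[Proof of Theorem \ref{lower}]
Let $C\subset B_N$ be a dense open set and $Y=X\times C$. The map $\iota=(g,\pi):\E_C\to Y$ is proper and birational onto its image $W_0$. Let $Z$ be the divisor on $\E_C$ given by the section $o+Q$ minus the section $o$.

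If $C$ is small enough there is a function $\varphi$ on $\E_C$ with $\div\varphi=NZ$. The group $CH_0(X_L)$ is the direct limit of the groups $CH^2(X\times C)$, and $mf_*Q=0$. So after shrinking $C$ again there are surfaces $W_i\subset Y$ and functions $\psi_i$ with $\sum\div\psi_i=m\,\iota_*Z$. Then
$$\xi=m\,(W_0,\varphi)-N\sum_i(W_i,\psi_i)$$
is a higher Chow cycle on $Y$.

The chain $\gamma(\varphi)$ on $\E_C$ is a cycle modulo $N$. Its class $\epsilon\in H^1(\E_C,\ZZ/N)$ is that of the \'etale cover defined by $\varphi^{1/N}$. As $Z$ has order exactly $N$ on a fibre, the restriction $\bar\epsilon\in\Lambda/N$ of $\epsilon$ to a fibre has order $N$. From the definition of $\xi$,
$$cl(\xi)\equiv m\,\iota_*\epsilon\pmod N.$$
Lemma \ref{hodge} and the projection formula now give
$$m\,\pi_*(\epsilon\cup g^*\tau)=0\quad\text{in }H^1(C,\ZZ/N).$$

The Leray spectral sequence is multiplicative. So $\pi_*(\epsilon\cup g^*\tau)$ is, up to sign, the homomorphism $s\mapsto\langle\bar\epsilon,\theta_N(s)\rangle$, where $\langle\ ,\ \rangle$ is the intersection form on $\Lambda/N$. The map $\pi_1(C)\to G_N$ is surjective, the form is perfect, and $\bar\epsilon$ has order $N$. By Lemma \ref{kummer} this homomorphism takes the value $c$. Hence $mc=0$ in $\ZZ/N$.
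\end{proof}

As a first use of the theorem we recover the existence of a non-torsion section with trivial class, the kind of section on which Voisin's appendix to \cite{huyb} is based.

\begin{cor}\label{section}
There is a point $o\in E(\bF)$ with $\kappa_{F(o)}(o)=0$, and a non-torsion point $P\in A(\bF)$ with $f_*P=0$ over $F(o,P)$.
\end{cor}

\begin{proof}
By Theorem \ref{existence}(a) and \eqref{lift}, there are infinitely many $x\in E(\bF)$ such that $\Gamma_x$ is a rational curve. Let $o$ be one of them. For any other such $x$, the class $f_*(x-o)$ vanishes over $F(o,x)$. If $x-o$ has finite order $N$, then Theorem \ref{lower} with $L_0=F(o)$ gives $N\mid c$. This accounts for only finitely many $x$, and we take $P=x-o$ for one of the rest.
\end{proof}

\section{Multisections of large height}\label{large}

\subsection{Degrees of curves}

In this section $V$ is a reduced quasi-projective scheme over $\C$, possibly reducible. Let $u:V\to U$ be a morphism to a projective variety with a chosen ample divisor $H_U$. For an integral curve $W\subset V$, let $\deg_uW$ be the degree of $u^*H_U$ on the smooth projective model of $W$. If $U$ is a smooth curve we take $H_U$ to be a point, and on a product we take the sum of the divisors from the factors.

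\begin{lem}\label{compare}
Let $u:V\to U$ and $v:V\to U_1$ be such morphisms, and suppose $u$ has finite fibres. There is a constant $c$ with $\deg_vW\leq c\deg_uW$ for every integral curve $W\subset V$.
\end{lem}

\begin{proof}
By Noetherian induction we may assume that $V$ is irreducible, and we may ignore the curves lying in any given proper closed subset. On a smooth projective model of $V$ to which $u$ and $v$ extend, $u^*H_U$ is big. So for some $c$ the divisor $c\,u^*H_U-v^*H_{U_1}$ is $\Q$-linearly equivalent to an effective one. It has non-negative degree on every curve outside the support of the latter.
\end{proof}

The next lemma is a version with parameters of Silverman's specialization theorem \cite{silv}.

\begin{lem}\label{special}
Let $b:V\to B$ and $u:V\to U$ be morphisms such that $(b,u)$ has finite fibres. Let $\delta$ be a section of $b^*\A$. There are constants $c$ and $e_0$ such that
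$$\deg_bW\leq c\deg_uW$$
for every integral curve $W\subset V$ on which $\delta$ is torsion of order greater than $e_0$.
\end{lem}

\begin{proof}
As before we may assume $V$ is irreducible and ignore a proper closed subset. If $\delta$ is torsion on $V$, take $e_0$ to be its order. If $u$ is generically finite onto its image, shrink $V$ and apply Lemma \ref{compare}.

In the remaining case $\delta$ is not torsion, and the generic fibre of $V$ over its image under $u$ is a curve. Let $\Theta$ be the regular projective model of this curve. The map $b$ is non-constant on each geometric component of $\Theta$. By (H3) there is an integer $m$ such that the rational function $\phi=w(m\delta)$ on $V$ satisfies
$$\deg(\phi|_\Theta)>(c_0+1)\deg(b|_\Theta),$$
where $c_0$ is the constant of (H2), which we take to be an integer.

Pass to a smooth projective model of $V$ on which $b$, $u$ and $\phi$ are morphisms, and let $\Phi$ be a fibre of $b$. The divisor
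$$\Delta=\phi^*\OO_{\PP^1}(1)-(c_0+1)\Phi$$
has positive degree on the generic fibre of $u$. So $u_*\OO(i\Delta)\neq0$ for some $i>0$. Hence, for some $c$, the divisor $\Delta+c\,u^*H_U$ is $\Q$-linearly equivalent to an effective one. We ignore the curves in the support of that effective divisor, and those on which $m\delta$ vanishes.

Let $W$ be one of the remaining curves, with $\delta|_W$ torsion. We may assume $\deg_bW>0$. Then $m\delta|_W$ is a non-zero torsion point of $A$ over $\C(W)$, so $\deg_\phi W\leq c_0\deg_bW$ by (H2). Therefore
$$0\leq\deg_\phi W-(c_0+1)\deg_bW+c\deg_uW\leq-\deg_bW+c\deg_uW.\qedhere$$
\end{proof}

\subsection{The image of a multisection}

\begin{prop}\label{birational}
If $x\in E(\bF)$ and $h(x)$ is sufficiently large, then $\Gamma_x$ is a curve and $D_x\to\Gamma_x$ is birational. Thus $\C(\Gamma_x)=F(x)$ and $H\cdot\Gamma_x\geq h(x)$.
\end{prop}

\begin{proof}
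Only finitely many curves on $S$ miss $g^{-1}(X^\circ)$, so we may assume that $D_x$ meets this set. Then $\Gamma_x$ is a curve. Let
$$V=\{(s_1,s_2)\in S\times S\ :\ s_1\neq s_2,\ \ g(s_1)=g(s_2)\in X^\circ\},$$
and put $u=(\pi(s_1),\pi(s_2))$ and $v=g(s_1)$. By the choice of $X^\circ$ we have $\pi(s_1)\neq\pi(s_2)$ on $V$. Two different members of the family meet in a finite set, so $u$ has finite fibres. Let $c$ be the constant of Lemma \ref{compare}.

If $D_x\to\Gamma_x$ is not birational, there is an integral curve $W\subset V$ which dominates $D_x$ under both projections. The two projections have the same degree $r$, since they induce the same map to $\Gamma_x$. So
$$r\,(g^*H\cdot D_x)=\deg_vW\leq c\deg_uW=2cr\,[F(x):F],$$
that is, $h(x)\leq2c$.
\end{proof}

\subsection{Passing from one family to another}

By Theorem \ref{existence}(b) we can fix a second family, parametrized by $B'$. After shrinking the bases, the two families have no member in common. We choose $X^\circ$ so that it has the required properties for both.

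\begin{prop}\label{twofamilies}
There are a constant $h_0$ and an integer $e\geq1$ with the following property. Let $x'\in E'(\overline{F'})$ with $h'(x')>h_0$, and let $\Gamma=\Gamma'_{x'}$. Then
\begin{itemize}
\item[(a)] $\C(\Gamma)=F'(x')$ and $H\cdot\Gamma\geq h'(x')$;
\item[(b)] $\Gamma=\Gamma_x$ for some $x\in E(\bF)$ with $[F(x):\C(\Gamma)]\leq\deg g$;
\item[(c)] if $\sigma\in\Gal(\bF/F)$ and $\sigma x-x\in A(\bF)$ is torsion, then $e(\sigma x-x)=0$.
\end{itemize}
\end{prop}

\begin{proof}
Part (a) is Proposition \ref{birational} for the second family. If $h_0$ is large then $\Gamma$ meets $X^\circ$ and has degree greater than $d$. So it is not a member of the first family, and (b) follows from \eqref{lift}.

For (c), let $V\subset S\times S\times S'\times S'$ consist of the points $(s_1,s_2,s'_1,s'_2)$ with
$$\pi(s_1)=\pi(s_2),\qquad g(s_i)=g'(s'_i)\in X^\circ\quad(i=1,2).$$
On $V$ define
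$$b=\pi(s_1),\qquad u=(\pi'(s'_1),\pi'(s'_2)),\qquad v=(g(s_1),g(s_2)),\qquad\delta=s_2-s_1.$$
A member of the first family meets a member of the second in a finite set, so $(b,u)$ has finite fibres. Let $c$ and $e_0$ be given by Lemma \ref{special}. By Lemma \ref{compare} there is also a constant $c_1$ such that
$$\deg_vW\leq c_1(\deg_bW+\deg_uW)$$
for every integral curve $W\subset V$. None of these constants depends on $x'$.

Both $g(x)$ and $g(\sigma x)$ are $\bF$-points of $X$ lying over the generic point of $\Gamma$. They lift to $\bF$-points $x'_1$ and $x'_2$ of $D'_{x'}$. Let $W\subset V$ be the closure of the image of $(x,\sigma x,x'_1,x'_2)$. It is an integral curve, and $\delta$ equals $\sigma x-x$ at its generic point. Both projections from $W$ to $S'$ dominate $D'_{x'}$. So $\deg_uW>0$, and the definition of the height gives
$$\deg_vW=h'(x')\deg_uW.$$

If $\sigma x-x$ is torsion of order greater than $e_0$, then $\deg_bW\leq c\deg_uW$, and hence $h'(x')\leq c_1(c+1)$. So it is enough to take $h_0\geq c_1(c+1)$ and $e=e_0!$.
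\end{proof}

\section{Curves of every order}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We keep the two families and the constants $h_0$ and $e$. By Corollary \ref{section}, fix $o\in E(\bF)$ with $\kappa_{F(o)}(o)=0$, and put
$$r=[F(o):F]\cdot\deg g.$$
Fix also $o'$ and $P'$ as in that corollary for the second family. Put $L'_0=F'(o',P')$, and let $c'$ be the constant of Theorem \ref{lower} for $L'_0$.

\medskip
{\em Step 1 -- A curve of large order and large height.} Let $N$ be a positive multiple of $c'\cdot r!\cdot den$, to be chosen large in Step 5. Let $Q'\in A'(\overline{F'})$ have order $N$, and put $L'=L'_0(A'[N])$. Consider
$$x'=o'+Q'+mP'\in E'(L').$$
By (H1) we have $h'(x')>h_0$ for large $m$. Let $\Gamma$ and $x$ be as in Proposition \ref{twofamilies}.

By \eqref{additive}, $\kappa_{L'}(x')=f'_*Q'$. By Theorem \ref{lower} this class is torsion, of order divisible by $r!\cdot den$. Since $\C(\Gamma)\subset L'$, it follows from \eqref{transfer} that $\Gamma$ is a constant cycle curve whose order is divisible by $r!\cdot den$.

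The field $K=F(o,x)$ has degree at most $r$ over $\C(\Gamma)$. Applying \eqref{transfer} once more, we see that $\kappa_K(x)$ is torsion of order divisible by $den$.

\medskip
{\em Step 2 -- A section of the first family.} Let $\lambda:E\to A$ be the morphism $y\mapsto e\,(d[y]-f^*H)$. It is defined over $F$ and has degree $(de)^2$. Put
$$Q=\lambda(x),\qquad L=F(o,Q)\subset K.$$
Over $K$ we have $f_*Q=de\,\kappa_K(x)$ by \eqref{additive}, and this has finite order divisible by $n$. So the order $M$ of $f_*Q$ in $CH_0(X_L)$ is finite and divisible by $n$.

For $\sigma\in\Gal(\bF/F)$ we have $\sigma Q-Q=de\,(\sigma x-x)$. Hence Proposition \ref{twofamilies}(c) gives
\begin{equation}\label{rigid}
\sigma Q-Q\ \text{ is torsion}\quad\Longrightarrow\quad\sigma Q=Q.
\end{equation}
If $Q$ is torsion then \eqref{rigid} shows that $Q\in A(F)$. By (H4) this leaves finitely many possibilities for $x$, and so for $\Gamma$. But $H\cdot\Gamma\geq h'(x')$ tends to infinity with $m$. We fix $m$ so large that $Q$ is not torsion.

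\medskip
{\em Step 3 -- The curves of order $n$.} For a positive integer $a$ put
$$y_a=o+aQ\in E(L).$$
An automorphism $\sigma$ of the Galois closure of $L/F$ fixes $y_a$ exactly when
$$a(\sigma Q-Q)=o-\sigma o.$$
If $\sigma Q\neq Q$, then by \eqref{rigid} this holds for at most one value of $a$. If $\sigma Q=Q$, it says that $\sigma o=o$, so that $\sigma$ fixes $L$. There are finitely many $\sigma$, so $F(y_a)=L$ for all large $a$.

By (H1) and Proposition \ref{birational}, for all large $a$ the curve $\Gamma_{y_a}$ has function field $L$. Let $C$ be the smooth projective curve with this function field. Then $f(y_a)$ is a morphism $C\to X$ which is birational onto $\Gamma_{y_a}$. The class defining the order of $\Gamma_{y_a}$ is
$$\kappa_L(y_a)=\kappa_L(o)+a\,f_*Q=a\,f_*Q.$$
If $a\equiv M/n\pmod M$, this class has order exactly $n$. We let the $\nu_j$ be the morphisms $f(y_a)$ for all large $a$ in this residue class.

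\medskip
{\em Step 4 -- Density.} Let $B_1\subset C$ be the inverse image of $B$. By Lemma \ref{dense}, there is a dense set of $t\in B_1(\C)$ for which $MQ(t)$ generates a dense subgroup of the compact group $\A_t(\C)$. For such $t$ the large positive multiples of $MQ(t)$ are already dense. So the points $y_a(t)$, with $a$ as in Step 3, are dense in the fibre of $S$ over the image of $t$. The union of the curves $D_{y_a}$ is therefore dense in $S$. As $g$ is surjective, the union of the $\nu_j(C)$ is dense in $X$.

\medskip
{\em Step 5 -- Gonality.} For a finite extension $K_2/K_1$ of function fields of complex curves one has
$$\gon K_1\leq\gon K_2\leq[K_2:K_1]\gon K_1.$$
The field $K$ has degree at most $(de)^2$ over $L$, and it contains $\C(\Gamma)=F'(x')$. The field $L'_0(Q')=L'_0(x')$ has degree at most $[L'_0:F']$ over $F'(x')$. Since $A'$ has non-constant $j$-invariant and $Q'$ has order $N$, the field $L'_0(Q')$ contains the function field of the modular curve $X_1(N)$. Hence
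$$\gon C\ \geq\ \frac{\gon X_1(N)}{(de)^2\,[L'_0:F']}.$$
By Abramovich \cite{abra}, the gonality of the modular curve of a congruence subgroup of $PSL_2(\ZZ)$ is at least $7/800$ times the index. The denominator above does not depend on $N$, so $\gon C>k$ if $N$ is large.
\end{proof}

\begin{rem}
The argument gives no useful bound for the degree of a curve of order $n$, and it says nothing about smooth curves. It also uses characteristic zero in an essential way, in Lemma \ref{hodge} and in Proposition \ref{birational}.
\end{rem}

\section{Some consequences}\label{consequences}

\subsection{Torsion multisections of elliptic $K3$ surfaces}

When $X$ is itself elliptic, Theorem \ref{lower} nearly determines the orders of the curves of torsion points considered in \cite{huyb}.

\begin{cor}
Let $X\to\PP^1$ be an elliptic $K3$ surface with a section and with non-constant $j$-invariant. There is an integer $c\geq1$ with the following property. Let $\Gamma$ be an integral multisection whose generic point has order $N$ in the generic fibre. Then the order of the constant cycle curve $\Gamma$ divides $N$ and is divisible by $N/\gcd(N,c)$. In particular it equals $N$ whenever $N$ is prime to $c$.
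\end{cor}

\begin{proof}
Take $S=X$ and $L_0=F$, and let $o$ be the zero section. It is a rational curve, so $\kappa_F(o)=0$. We have $\Gamma=\Gamma_{o+Q}$ with $Q$ of order $N$, and $\C(\Gamma)=F(Q)\subset F(A[N])$. The order of $\Gamma$ is that of $f_*Q$ over $F(Q)$, which divides $N$. The lower bound follows from Theorem \ref{lower} and \eqref{transfer}.
\end{proof}

\subsection{Other ground fields}

\begin{cor}
Let $X$ be a projective $K3$ surface over an algebraically closed field of characteristic zero, for instance over $\overline\Q$. For all $n$ and $k$, the constant cycle curves of order exactly $n$ and gonality greater than $k$ are Zariski dense in $X$.
\end{cor}

\begin{proof}
In characteristic zero, constant cycle curves descend along extensions of algebraically closed fields, and their order is unchanged by such extensions \cite[Section 3]{huyb}. The gonality is unchanged as well. The surface $X$ is defined over a countable algebraically closed field. Embed that field in $\C$ and apply Theorem \ref{main}.
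\end{proof}

\end{document}
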